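# Semidefinite Programming in the Time of One Newton Step

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fastest known high-accuracy algorithms for a semidefinite program with $m\ge n$ dense $n\times n$ constraint matrices read the whole input about $\sqrt n$ times, so they take at least $mn^{5/2}$ time. We break this barrier for general programs. Our algorithm takes $mn^{9/4}$ time plus the time to form one Gram matrix of the constraints, up to a factor $n^{o(1)}\log(1/\varepsilon)$. This is the cost of a single textbook Newton step. For $m=n$ the exponent drops from $3.5$ to $3.25$, and it drops for every $m=n^x$ with $5/8<x<2$. The main tool is a sampling algorithm that jumps over $n^{1/4}$ interior point iterations for the price of polylogarithmically many passes over the input.

## 1. Introduction

We consider the semidefinite program (SDP)
$$
\mathrm{OPT}=\min\{\langle C,X\rangle:\ \langle A_i,X\rangle=b_i\ (1\le i\le m),\ X\succeq0\}. \tag{1}
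$$
The matrices lie in the space $\mathbb S^n$ of real symmetric $n\times n$ matrices, and the $A_i$ are linearly independent. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_p$ for the operator, Frobenius and Schatten norms.

We are given $R$ such that some optimal solution has operator norm at most $R$. For $0<\varepsilon\le1/2$, an *$\varepsilon$-solution* is a matrix $X\succeq0$ with
$$
\langle C,X\rangle\le \mathrm{OPT}+\varepsilon R\|C\|,\qquad |\langle A_i,X\rangle-b_i|\le\varepsilon\,(R\|A_i\|_1+|b_i|)\quad\text{for all } i .
$$
This implies the guarantee used in [JKL+20, HJS+22, SYYZ23]. As in those papers, we count operations on real numbers and charge $n^{\omega+o(1)}$ for a symmetric eigendecomposition. We do not analyze bit complexity.

Here $\omega\le9/4$ is the matrix multiplication exponent [OAI26]. We write $\mathcal M(a,b,c)$ for the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix. The notation $O^*$ hides $n^{o(1)}$ factors, and $\widetilde O$ hides powers of $\log n$.

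### 1.1 Previous results

Omitting the dependence on $\log(1/\varepsilon)$, the best known running times are:

- $O^*(\sqrt n\,(mn^2+m^\omega+n^\omega))$, by Jiang, Kathuria, Lee, Padmanabhan and Song [JKL+20];
- $O^*(\sqrt n\,(m^2+n^4)+m^\omega+n^{2\omega})$, by Huang, Jiang, Song, Tao and Zhang [HJS+22];
- $O^*(m^{3/2}n^2+n^\omega)$ for $m\le n$, by Song and Zhang [SZ26], which improves on cutting plane methods.

Each bound is at least $\sqrt{\min(m,n)}$ times the input size $mn^2$. The authors of [JKL+20] describe reading the input in every iteration as a natural barrier, and argue that the techniques that avoid it in linear programming are unlikely to help.

Song, Yang, Yang and Zhang [SYYZ23] attacked this barrier by maintaining sketches of the Kronecker-structured projection in the Newton step. Their data structure requires all iterates to share an eigenbasis. They observe that this requirement makes the SDP a linear program.

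### 1.2 New results

**Theorem 1.** Let $m=n^x$. There is a randomized algorithm that always returns an $\varepsilon$-solution of (1), in expected time $O^*(\mathcal T\log(1/\varepsilon))$, where
$$
\mathcal T=\begin{cases} mn^{9/4}+n^{2+x+x^2/8}, & 1\le x\le2,\\[2pt] m^{5/4}n^2+m^{1/2}n^{21/8}, & 5/8\le x\le1.\end{cases}
$$
In particular, $\mathcal T=O(m^{5/4}n^2)$ whenever $m\ge n^{5/6}$.

The table compares the exponents of $n$.

| $m$ | $n^{5/6}$ | $n$ | $n^{5/4}$ | $n^{3/2}$ | $n^{7/4}$ | $n^2$ |
|---|---|---|---|---|---|---|
| Best previous | 3.25 | 3.5 | 3.75 | 4 | 4.438 | 4.5 |
| Theorem 1 | 3.042 | 3.25 | 3.5 | 3.782 | 4.133 | 4.5 |

At $m=\Theta(n^2)$ the previous bound is already $m^{9/4}$, the cost of solving an $m\times m$ linear system.

A textbook Newton step rescales each $A_i$, in total time $mn^{9/4}$, and then forms the Gram matrix of the results. The best known bound for the Gram matrix is $\mathcal M(m,n^2,m)=O^*(n^{2+x+x^2/8})$ [Uzn26]. So for $m\ge n$, Theorem 1 solves the entire program in the time of one such step.

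Two gaps remain. Batching the $m$ rescalings makes a single step somewhat cheaper than our bound when $x<\sqrt2$, for example $n^{3.125}$ at $m=n$. We also do not reach the ideal bound $mn^2+m^\omega+n^\omega$ asked for in [HJS+22].

Our second result shows that projection maintenance can be dropped altogether if one is willing to write down the projection matrix.

**Theorem 2.** An $\varepsilon$-solution of (1) can be found by forming $\widetilde O(\log(1/\varepsilon))$ projection matrices of size $O(n^2)\times O(n^2)$ and doing $\widetilde O(n^4\log(1/\varepsilon))$ further work, both in expectation. The total expected time is $O^*(\mathcal M(n^2,m,n^2)\log(1/\varepsilon))$.

For a linear program with $n$ variables and $m$ equations, the projections have size $O(n)\times O(n)$ and the further work is $\widetilde O(n^2\log(1/\varepsilon))$. The total expected time is $O^*(\mathcal M(n,m,n)\log(1/\varepsilon))$.

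Thus the $n^{4.5}$ work that [HJS+22] spend outside matrix multiplication, which was the target of [SYYZ23], drops to $n^4$ for every SDP.

For linear programs, there is no additive term such as $n^{2+1/6}$ [CLS19] or $n^{2+1/18}$ [JSWZ21]. For $m=n^x$ with $0.861<x<1$, our bound is polynomially below both $n^{9/4}$ and the bound $mn+m^{2.5}$ of [BLL+21].

### 1.3 The idea

Consider two points of the central path that are $\sqrt K$ short steps apart. In suitable coordinates, their difference is the sum of a *bulk* of Frobenius norm $O(\sqrt K)$ and a *spike* of nuclear norm $O(K)$.

The second point is the zero of a cocoercive operator. This lets us find the bulk with polylogarithmically many exact evaluations of the operator. We find the spike with $\widetilde O(K)$ steps of mirror descent. These steps need the operator only up to noise of *operator norm* about $\sqrt K$, and for that it suffices to read $\widetilde O(m+nK)$ coefficients of each constraint matrix.

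With $K=\sqrt n$ and $n\le m\le n^{3/2}$, all these steps together cost $O^*(mn^2)$. The scaling is frozen while they run, so it does not matter that the eigenvectors move.

Several ingredients are known:

- The divergence of Section 3 and its value along the central path come from Permenter [Per20].
- The operator is the Douglas–Rachford residual [LM79].
- Mirror descent with $p$-norms goes back to [NY83].
- Sampling was used for low-accuracy SDP in [GH11], and sampling the difference from a reference point appears in [CJST19].
- Our two sampling bases follow [AM07] and [Gro11].
- The low-rank updates of Section 6 follow [JKL+20, HJS+22], with a dyadic schedule as in [LV21].

The new part is the bulk-and-spike method of Section 4, and its use with the estimator of Section 5 to take long steps at high accuracy.

## 2. Tools

Until Section 8, $n\ge2$ is a power of two. Put $\ell=\min(m,n)$, $q=2\log_2n$ and $p=q/(q-1)$. Then
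$$
\|g\|_q^2\le2\|g\|^2,\qquad \|a\|_F\le\|a\|_p\le\|a\|_1 .
$$

**Matrix concentration** [Tro16, Theorem I]. If $Y_1,\dots,Y_s\in\mathbb S^n$ are independent with mean zero, then
$$
\mathbb E\Big\|\sum_iY_i\Big\|^2\le O(\log^2n)\Big(\Big\|\sum_i\mathbb EY_i^2\Big\|+\mathbb E\max_i\|Y_i\|^2\Big). \tag{2}
$$

**Mirror descent.** Let $h,\varrho>0$ and $g_1,\dots,g_T\in\mathbb S^n$. Put $G_t=-h\sum_{t'<t}g_{t'}$ and
$$
a_t=\min\{\varrho,\|G_t\|_q\}\,\big(G_t/\|G_t\|_q\big)^{q-1}, \tag{3}
$$
with $a_t=0$ if $G_t=0$. Then $\|a_t\|_p\le\varrho$, and every $a\in\mathbb S^n$ with $\|a\|_p\le\varrho$ satisfies
$$
\sum_{t=1}^T\langle g_t,a_t-a\rangle\le\frac{\varrho^2}{2h}+qh\sum_{t=1}^T\|g_t\|^2 . \tag{4}
$$

To see this, let $\phi$ be $\frac12\|\cdot\|_p^2$ restricted to the ball of radius $\varrho$. It is $(p-1)$-strongly convex in $\|\cdot\|_p$ [BCL94]. So its conjugate $\phi^*$ is $(q-1)$-smooth in $\|\cdot\|_q$. Since $q$ is even, $a_t=\nabla\phi^*(G_t)$. Hence
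$$
\phi^*(G_{t+1})\le\phi^*(G_t)-h\langle g_t,a_t\rangle+qh^2\|g_t\|^2 .
$$
Sum over $t$, and use $\phi^*(0)=0$ and $\phi^*(G_{T+1})\ge\langle G_{T+1},a\rangle-\varrho^2/2$.

**Lipschitz functions.** If $\psi:\mathbb R\to\mathbb R$ is 1-Lipschitz and $u,v\in\mathbb S^n$ have eigenpairs $(\lambda_i,u_i)$ and $(\mu_j,v_j)$, then
$$
\|\psi(u)-\psi(v)\|_F^2=\sum_{i,j}(\psi(\lambda_i)-\psi(\mu_j))^2\langle u_i,v_j\rangle^2\le\|u-v\|_F^2 . \tag{5}
$$

## 3. Geometry of the central path

For $V,W\succ0$, let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $V^{-1}W$. With $f(\lambda)=\lambda+\lambda^{-1}-2=(\lambda-1)^2/\lambda$, define
$$
D(V,W)=\sum_jf(\lambda_j)=-\langle V-W,\,V^{-1}-W^{-1}\rangle,\qquad d(V,W)=\Big(\sum_j\ln^2\lambda_j\Big)^{1/2}.
$$
Both functions are symmetric and invariant under simultaneous congruence. The function $D$ is convex in each argument. The function $d$ is a metric [Bha07, Chapter 6], and $d^2\le D$.

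Until Section 8, assume that (1) and its dual are strictly feasible. Let $\mathcal L=\operatorname{span}\{A_i\}$. For each real $t$ there is a unique $Z(t)\succ0$ with
$$
\langle A_i,Z(t)\rangle=e^tb_i\quad\text{for all } i,\qquad Z(t)^{-1}-e^tC\in\mathcal L. \tag{6}
$$
This is the usual central path. The matrices $X=e^{-t}Z(t)$ and $S=e^{-t}Z(t)^{-1}$ are primal and dual feasible, and $XS=e^{-2t}I$.

**Lemma 3.**

(a) $D(Z(t),Z(t'))=2n(\cosh(t-t')-1)$. This is at most $2n(t-t')^2$ when $|t-t'|\le1$.

(b) If $D(U,V)\le1$, then $D(U,W)\le5(1+D(V,W))$.

(c) Let $\frac12I\preceq V\preceq2I$ and $D(V,W)\le E$. Then
$$
(W-W^{-1})-(V-V^{-1})=\xi+a,\qquad \|\xi\|_F^2\le32E,\qquad\|a\|_1\le6E,
$$
for some $\xi,a\in\mathbb S^n$.

*Proof.* (a) The difference of two primal feasible matrices is orthogonal to $\mathcal L$, and the difference of two dual slacks lies in $\mathcal L$. Therefore
$$
0=\langle X-X',S-S'\rangle=n(e^{-2t}+e^{-2t'})-e^{-t-t'}\big(D(Z(t),Z(t'))+2n\big).
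$$

(b) By invariance, take $V=I$, and put $\Delta=D(I,W)$. Expanding gives
$$
D(U,W)=D(U,I)+\Delta+\langle U^{-1}-I,W-I\rangle+\langle U-I,W^{-1}-I\rangle .
$$
Since $(\lambda-1)^2=\lambda f(\lambda)$ and $\lambda\le f(\lambda)+2$, we have $\|W^{\pm1}-I\|_F^2\le\Delta(\Delta+2)\le(\Delta+1)^2$. Likewise $\|U^{\pm1}-I\|_F\le2$. Now apply Cauchy–Schwarz.

(c) Write $W=V^{1/2}YV^{1/2}$. The matrix to be decomposed is
$$
V^{1/2}(Y-I)V^{1/2}-V^{-1/2}(Y^{-1}-I)V^{-1/2}.
$$
Let $\xi$ be the contribution of the eigenvalues $\lambda\in[1/2,2]$ of $Y$, and let $a$ be the rest.

For $\lambda\in[1/2,2]$ we have $(\lambda^{\pm1}-1)^2\le2f(\lambda)$. For all other $\lambda$,
$$
|\lambda-1|+|\lambda^{-1}-1|=f(\lambda)\,\frac{\lambda+1}{|\lambda-1|}\le3f(\lambda).
$$
Congruence by $V^{\pm1/2}$ increases each Schatten norm by a factor of at most 2. So $\|\xi\|_F\le4\sqrt{2E}$ and $\|a\|_1\le6E$. ∎

## 4. Contracting the divergence

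Fix an orthogonal projection $P$ on $\mathbb S^n$ and an unknown target $W_*\succ0$. Write $P^\perp$ for the complementary projection. We assume that we know
$$
c=PW_*-P^\perp W_*^{-1}.
$$

The map $W\mapsto w=W-W^{-1}$ is a bijection from the positive definite matrices to $\mathbb S^n$. With $\psi(w)=(w^2+4I)^{1/2}$, its inverse is given by $W^{\pm1}=(\psi(w)\pm w)/2$. In this section and the next, $w$ and $W$ with the same subscript correspond in this way. Define the *residual*
$$
r(w)=P(W-W_*)-P^\perp(W^{-1}-W_*^{-1})=P\psi(w)-W^{-1}-c. \tag{7}
$$

Put $\Delta_1=W-W_*$ and $\Delta_2=W^{-1}-W_*^{-1}$. Then
$$
\langle P\Delta_1-P^\perp\Delta_2,\ \Delta_1-\Delta_2\rangle=\|P\Delta_1\|_F^2+\|P^\perp\Delta_2\|_F^2-\langle\Delta_1,\Delta_2\rangle .
$$
This is the identity on which the method rests:
$$
\langle r(w),\,w-w_*\rangle=\|r(w)\|_F^2+D(W,W_*). \tag{8}
$$
It first gives a way to certify that we are close to the target.

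**Lemma 4.** Let $\frac12I\preceq W\preceq2I$. If $\|r(w)\|_F\le1/12$, then $D(W,W_*)\le1$. If $D(W,W_*)\le10^{-4}$, then $\|r(w)\|_F\le1/12$.

*Proof.* Write $r=r(w)$ and $D=D(W,W_*)$. By (8) and Lemma 3(c),
$$
\|r\|_F^2+D\le\|r\|_F\,\big(6D+\sqrt{32D}\big).
$$
In the first case, $D/2\le\sqrt{32D}/12$, so $D\le8/9$. In the second case, $\|r\|_F\le6D+\sqrt{32D}<1/12$. ∎

A *$(\nu,T)$-estimator*, where $\nu\ge1$, takes $z,a\in\mathbb S^n$ and uses fresh randomness to return $g\in\mathbb S^n$ with
$$
\mathbb Eg=r(z+a),\qquad\mathbb E\|g\|^2\le\nu\Big(\|r(z+a)\|_F^2+\frac{\|a\|_F^2}{T}\Big). \tag{9}
$$
The norm on the left is the operator norm. The Frobenius norm of $g$ may be much larger.

**Procedure Contract$(W_0,E,\beta)$.** Set
$$
\varrho=6E,\qquad h=\frac1{2q\nu},\qquad T=\lceil144q\nu E/\beta\rceil,\qquad M=\lceil32/\beta\rceil,\qquad z=w_0 .
$$
Run $M$ epochs, each consisting of two parts.

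1. For $t=1,\dots,T$, compute $a_t$ by (3) from the earlier estimates of this epoch. Put $w_t=z+a_t$, and draw $g_t$ from a $(\nu,T)$-estimator at $(z,a_t)$.
2. Compute $\bar r=\frac1T\sum_tr(w_t)$ exactly, and replace $z$ by $z-\bar r$.

Return the average $\overline W$ of all $MT$ matrices $W_t$.

By (7), part 2 needs only one application of $P$, namely to the average of the matrices $\psi(w_t)$.

**Lemma 5.** If $\frac12I\preceq W_0\preceq2I$ and $D(W_0,W_*)\le E$, then $\mathbb E\,D(\overline W,W_*)\le\beta E$.

*Proof.* By Lemma 3(c), write $w_*=z_*+a_*$ with $\|z_*-w_0\|_F^2\le32E$ and $\|a_*\|_p\le\varrho$.

Condition on the start of an epoch, and let $r_t=r(w_t)$. The matrix $a_t$ is determined before $g_t$ is drawn, and $\|a_t\|_F\le\varrho$. Taking expectations in (4) and using (9),
$$
\mathbb E\sum_t\langle r_t,a_t-a_*\rangle\le q\nu\varrho^2+\frac{\varrho^2}{2}+\frac12\,\mathbb E\sum_t\|r_t\|_F^2 .
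$$
The first two terms on the right sum to at most $72q\nu E^2\le T\beta E/2$. By (8),
$$
\langle r_t,a_t-a_*\rangle=\|r_t\|_F^2+D(W_t,W_*)-\langle r_t,z-z_*\rangle .
$$
Let $\overline D=\frac1T\sum_tD(W_t,W_*)$. Substitute, divide by $T$, and use $\|\bar r\|_F^2\le\frac1T\sum_t\|r_t\|_F^2$. This gives
$$
\mathbb E\Big[\overline D+\tfrac12\|\bar r\|_F^2-\langle\bar r,z-z_*\rangle\Big]\le\frac{\beta E}2 .
$$
Equivalently,
$$
\mathbb E\Big[\overline D+\tfrac12\|(z-\bar r)-z_*\|_F^2\Big]\le\tfrac12\|z-z_*\|_F^2+\frac{\beta E}2 .
$$
These inequalities telescope over the epochs. So the mean of $\mathbb E\overline D$ over the epochs is at most $16E/M+\beta E/2\le\beta E$. Convexity of $D(\cdot,W_*)$ finishes the proof. ∎

## 5. Estimating the residual in sublinear time

Now let $P$ be the projection onto the span of linearly independent matrices $B_1,\dots,B_m\in\mathbb S^n$. Suppose we are given the $B_i$ and the inverse of their Gram matrix $H$. Then
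$$
Pu=\sum_iy_iB_i,\qquad y=H^{-1}\big(\langle B_i,u\rangle\big)_{i\le m}. \tag{10}
$$
The same formula defines $P$ on nonsymmetric matrices. An exact application costs $O(mn^2)$.

Index the coordinates of $\mathbb R^n$ by $\mathbb F_2^{\log_2n}$, and define $n^2$ signed permutation matrices by
$$
\Phi_{\alpha,\alpha'}\,e_j=(-1)^{\alpha'\cdot j}e_{j+\alpha}.
$$
They are pairwise orthogonal, with $\|\Phi\|=1$ and $\|\Phi\|_F^2=n$. For a uniformly random $\Phi$ and any matrix $v$, it follows that
$$
\mathbb E\big[n\langle\Phi,v\rangle\Phi\big]=v,\qquad\mathbb E\big\|n\langle\Phi,v\rangle\Phi\big\|^2=n\|v\|_F^2 . \tag{11}
$$
All the coefficients $\langle\Phi,v\rangle$ can be computed in $O(n^2\log n)$ time by $n$ Walsh–Hadamard transforms.

**Lemma 6.** Suppose that $c$, $P\psi(z)$ and all coefficients $\langle\Phi,B_i\rangle$ are stored. There is $\nu=O(\log^2n)$ such that, for every integer $T\ge1$, there is a $(\nu,T)$-estimator that runs at $(z,a)$ in time $O^*(n^\omega+m^2+m\ell T)$.

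*Proof.* Let $s=m+n+\ell T$, $w=z+a$, $r=r(w)$ and $u=\psi(w)-\psi(z)$. By (5), $\|u\|_F\le\|a\|_F$. We sample both the input and the output of $P$.

*Sampling the input.* If $u=0$, set $\tilde u=0$. Otherwise draw $s$ independent positions $(j,k)$ with probabilities
$$
\pi_{jk}=\frac12\Big(\frac{u_{jk}^2}{\|u\|_F^2}+\frac1{n^2}\Big),
$$
and let $\tilde u$ be the average of the matrices $(u_{jk}/\pi_{jk})\,e_je_k^\top$. Then $\mathbb E\tilde u=u$, and
$$
u_{jk}^2/\pi_{jk}\le2\|u\|_F^2,\qquad|u_{jk}|/\pi_{jk}\le n\|u\|_F .
$$
The second inequality is the AM–GM inequality.

Let $O_1,\dots,O_m$ be an orthonormal basis of the range of $P$. Expanding in this basis gives
$$
\Sigma:=\sum_{j,k}\big(P(e_je_k^\top)\big)^2=\sum_iO_i^2 .
$$
So $\operatorname{tr}\Sigma=m$. Also $\|\Sigma\|\le n$, because for a unit vector $\theta$, Bessel's inequality gives
$$
\theta^\top\Sigma\theta=\sum_j\sum_i\langle O_i,e_j\theta^\top\rangle^2\le n .
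$$

One projected sample $Y=(u_{jk}/\pi_{jk})P(e_je_k^\top)$ is symmetric. It satisfies $\mathbb EY^2\preceq2\|u\|_F^2\Sigma$ and $\|Y\|\le n\|u\|_F$. Let $\mathsf e=P(\tilde u-u)$. Taking traces for the first bound below, and using (2) for the second,
$$
\mathbb E\|\mathsf e\|_F^2\le\frac{2m}s\|u\|_F^2,\qquad\mathbb E\|\mathsf e\|^2\le O(\log^2n)\Big(\frac ns+\frac{n^2}{s^2}\Big)\|u\|_F^2 .
$$
Since $s\ge n$ and $\|\mathsf e\|\le\|\mathsf e\|_F$, the better of these two bounds gives
$$
\mathbb E\|\mathsf e\|^2\le O(\log^2n)\,\frac{\ell}{s}\,\|u\|_F^2 .
$$

*Sampling the output.* Define, without computing it,
$$
v=P\tilde u+\big(P\psi(z)-W^{-1}-c\big)=r+\mathsf e .
$$
Draw independent uniform $\Phi_1,\dots,\Phi_s$, and return
$$
g=\frac ns\sum_{i=1}^s\langle\Phi_i,v\rangle\,\frac{\Phi_i+\Phi_i^\top}2 .
$$
Since $v$ is symmetric, (11) gives $\mathbb E[g\mid v]=v$. Hence $\mathbb Eg=r$.

Both terms on the right of (2) are at most $\sum_i\mathbb E\|Y_i\|^2$. So (2) and (11) give
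$$
\mathbb E\|g-v\|^2\le O(\log^2n)\,\frac ns\,\mathbb E\|v\|_F^2\le O(\log^2n)\,\frac ns\Big(\|r\|_F^2+\frac{2m}s\|u\|_F^2\Big).
$$
We have $n/s\le1$ and $mn/s^2\le\ell/s\le1/T$. Writing $g=r+\mathsf e+(g-v)$ now proves (9).

*Cost.* Computing $W^{\pm1}$, $u$, and the coefficients of the explicit matrix $P\psi(z)-W^{-1}-c$ takes $O^*(n^\omega)$ time. The matrix $\tilde u$ has at most $s$ nonzero entries, so its vector $y$ in (10) costs $O(ms+m^2)$. Each number $\langle\Phi,P\tilde u\rangle=\sum_iy_i\langle\Phi,B_i\rangle$ then costs $O(m)$. The total is $O^*(n^\omega+ms)$, and $mn\le m^2+n^2$. ∎

The table of coefficients is built once per call of Contract, and each epoch applies $P$ exactly twice. So for $K\ge1$, $E=O(K)$ and $1/\beta=O(\log n)$, one call costs
$$
O^*(\mathcal C(K)),\qquad\mathcal C(K):=mn^2+K(n^\omega+m^2)+K^2m\ell. \tag{12}
$$

## 6. Changing coordinates

Lemma 5 needs coordinates in which the current point is close to the identity. A *frame* consists of an invertible matrix $F$, the matrices $B_i=F^\top A_iF$, their Gram matrix $H$, and $H^{-1}$.

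In this frame, a point $W$ is represented by $W^F=F^{-1}WF^{-\top}$. This change of coordinates preserves $D$ and $d$. The frame is *$\gamma$-adapted* to $W$ if $e^{-\gamma}I\preceq W^F\preceq e^\gamma I$.

For the target $W_*=Z(t)^F$, condition (6) gives
$$
c=e^t\Big(\sum_i(H^{-1}b)_iB_i-P^\perp(F^\top CF)\Big).
$$
So $c$ can be computed in $O^*(mn^2+n^\omega)$ time, without knowing $Z(t)$.

For $1\le k\le n$, put
$$
\mathcal U(k)=\mathcal M(mn,n,k)+\mathcal M(m,nk,m),
$$
and put $\mathcal U(k)=\mathcal U(n)$ for $k>n$. Building the $0$-adapted frame $F=W^{1/2}$ from scratch costs $O^*(\mathcal U(n))$.

**Lemma 7.** Let $F$ be $\gamma$-adapted to $V$, and let $W\succ0$ and $\eta>0$. Let $k$ be the number of eigenvalues of $W^F$ outside $[e^{-\gamma-\eta},e^{\gamma+\eta}]$. Then $k\le d(V,W)^2/\eta^2$. A frame that is $(\gamma+\eta)$-adapted to $W$ can be computed from $F$ in time $O^*(n^\omega+\mathcal U(k+1))$.

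*Proof.* Write $W^F=(V^F)^{1/2}Y(V^F)^{1/2}$. The matrix $Y$ has the same eigenvalues as $V^{-1}W$. By the Courant–Fischer theorem, the ordered eigenvalues of $W^F$ and $Y$ agree up to factors in $[e^{-\gamma},e^\gamma]$. So at least $k$ eigenvalues $\lambda$ of $Y$ have $|\ln\lambda|>\eta$. This proves the bound on $k$.

If $k=0$, keep the frame. Otherwise, let the diagonal matrix $\Lambda$ hold the $k$ outlying eigenvalues of $W^F$, and let $U$ hold their orthonormal eigenvectors. Put
$$
G=I+U(\Lambda^{1/2}-I)U^\top,\qquad F'=FG.
$$
This replaces those eigenvalues by 1 and leaves the others unchanged.

The matrices $B_i'=GB_iG$ are obtained by stacking the $B_i$ and using a constant number of products of cost $O^*(\mathcal M(mn,n,k))$. Expanding $H'_{ij}=\operatorname{tr}(G^2B_iG^2B_j)$ gives
$$
H'_{ij}-H_{ij}=\big\langle(I+G^2)B_iU(\Lambda-I),\ B_jU\big\rangle .
$$
Thus $H'-H$ is the product of an $m\times nk$ matrix and an $nk\times m$ matrix. Both factors can be formed in time $O^*(\mathcal M(mn,n,k))$.

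Update the inverse by the Woodbury identity if $nk\le m$, and invert $H'$ directly otherwise. In both cases, computing $H'$ and its inverse costs $O^*(\mathcal M(m,nk,m))$. ∎

## 7. Following the path

**Proposition 8.** Let $1\le K\le n$ be an integer and let $\tau\ge1$. Given $t_0$ and $W_0$ with $D(W_0,Z(t_0))\le1$, one can compute a feasible primal–dual pair with duality gap at most $5ne^{-2(t_0+\tau)}$. The expected time is $\tau$ times
$$
O^*\Big(\sqrt{n/K}\;\mathcal C(K)+\max_{K\le k\le n}\sqrt{n/k}\;\mathcal U(k)\Big). \tag{13}
$$

*Proof.* Put $t_j=t_0+j\sqrt{K/n}$ and $Z_j=Z(t_j)$ for $0\le j\le J:=\lceil\tau\sqrt{n/K}\rceil$. By Lemma 3(a), $D(Z_j,Z_{j+1})\le2K$.

Let $L\ge0$ be the least integer with $2^L\ge\sqrt{n/K}$, and put $\eta=(\ln2)/(L+1)$. Let $\sigma(j)$ be the number of ones among the last $L$ binary digits of $j$. We construct points $W_j$ and frames $F_j$ such that, with certainty,
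$$
D(W_j,Z_j)\le1\qquad\text{and}\qquad F_j\text{ is }\sigma(j)\eta\text{-adapted to }W_j .
$$

*Constructing $F_j$.* If $2^L$ divides $j$, build the frame from scratch. This happens $O(\tau)$ times.

Otherwise, let $2^v$ be the largest power of two dividing $j$. Apply Lemma 7 to $F_{j-2^v}$, noting that $\sigma(j-2^v)=\sigma(j)-1$. The triangle inequality for $d$ gives
$$
d(W_{j-2^v},W_j)\le2+2^v\sqrt{2K}\le4\sqrt k,\qquad k:=4^vK\in[K,n].
$$
So the update has rank at most $16k/\eta^2=\widetilde O(k)$, and it costs $O^*(n^\omega+\mathcal U(k))$. Each value of $v$ occurs at most $J/2^v=O(\tau\sqrt{n/k})$ times, and there are $O(\log n)$ values. The total is within the claimed bound.

*Constructing $W_{j+1}$.* By Lemma 3(b), $D(W_j,Z_{j+1})\le15K$. Put $E_i=15K\,2^{-i}$, and let $Q=O(\log n)$ be the least integer with $E_Q\le10^{-4}$. A *trial* starts from $V_0=W_j$ and does the following for $i=0,\dots,Q$, always with target $Z_{j+1}$.

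1. Apply Lemma 7 to $F_j$ with $\gamma=L\eta$, to get a temporary frame that is $(\ln2)$-adapted to $V_i$. If the rank would exceed $60K/\eta^2$, abandon the trial before performing the update.
2. If $i<Q$, run Contract$(V_i,E_i,1/(4Q))$ in this frame. Let $V_{i+1}$ be the result, in the original coordinates.
3. If $i=Q$, compute the residual of $V_Q$ exactly in this frame. Accept $W_{j+1}=V_Q$ if the residual has Frobenius norm at most $1/12$.

Repeat trials until one accepts. By Lemma 4, an accepted point always satisfies $D(W_{j+1},Z_{j+1})\le1$.

To bound the number of trials, suppose that $D(V_i,Z_{j+1})\le E_i$. This holds for $i=0$. Then $d(W_j,V_i)\le2\sqrt{15K}$, so step 1 does not abandon the trial. By Lemma 5 and Markov's inequality, the conditional probability that $D(V_{i+1},Z_{j+1})>E_{i+1}$ is at most $1/(2Q)$.

Hence, with probability at least $1/2$, all these bounds hold, and then the trial accepts by Lemma 4. Every trial costs $O^*(\mathcal C(K)+\mathcal U(K))$ by (12) and Lemma 7. Summing over the $J$ steps gives the claimed expected time.

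*The output.* Let $F$ be the frame of the last accepted test. Let $W=W_J^F$, let $W_*=Z_J^F$, and let $r$ be the residual. By (7),
$$
P(W-r-W_*)=0,\qquad P^\perp(W^{-1}+r-W_*^{-1})=0 .
$$
So the matrices
$$
X=e^{-t_J}F(W-r)F^\top,\qquad S=e^{-t_J}F^{-\top}(W^{-1}+r)F^{-1}
$$
satisfy the primal and dual linear constraints exactly. The eigenvalues of $W-r$ and $W^{-1}+r$ lie in $[5/12,\,25/12]$. Thus $X,S\succ0$ and $\langle X,S\rangle\le5ne^{-2t_J}$. ∎

## 8. Proofs of the theorems

### 8.1 Initialization

We use a variant of the embedding in [CLS19, JKL+20]. Scale $C$ so that $\|C\|=1$, unless $C=0$. Let $N$ be the least power of two with $N\ge n+2$, and put $\delta=\varepsilon/(3N)$. Define an SDP of dimension $N$ by
$$
\bar A_i=\operatorname{diag}(A_i,0,\dots,0,\ b_i/R-\operatorname{tr}A_i),\qquad\bar b_i=b_i/R\qquad(i\le m),
$$
$$
\bar A_{m+1}=I,\qquad\bar b_{m+1}=N,\qquad\bar C=\operatorname{diag}(\delta C,0,\dots,0,1).
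$$
Its constraint matrices are linearly independent. The identity is strictly primal feasible, and $\bar C+2I$ is a strictly feasible dual slack.

Choose $t_0$ with $e^{-2t_0}=2N$, and put $W_0=e^{t_0}I$ and $X_0=e^{-t_0}Z(t_0)$. The matrix $X_0-I$ is orthogonal to the span of the constraints, which contains $I$. Also $\|X_0-I\|_1\le2N$ and $\|\bar C\|\le1$. So (6) gives
$$
D(W_0,Z(t_0))=-\langle X_0-I,\,X_0^{-1}-I\rangle=-e^{2t_0}\langle X_0-I,\bar C\rangle\le1 .
$$

Proposition 8 with $\tau=O(\log(n/\varepsilon))$ now returns a feasible matrix whose objective is within $\delta^2$ of optimal. Let $X'$ be its leading $n\times n$ block, and let $\zeta\ge0$ be its last diagonal entry.

Let $X_{\rm opt}$ be optimal for (1) with $\|X_{\rm opt}\|\le R$. Then $\operatorname{diag}(X_{\rm opt}/R,\ N-\operatorname{tr}X_{\rm opt}/R,\ 0,\dots,0)$ is feasible for the new program. Therefore
$$
\delta\langle C,X'\rangle+\zeta\le\delta\,\mathrm{OPT}/R+\delta^2 .
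$$
It follows that $\langle C,RX'\rangle\le\mathrm{OPT}+\delta R$ and $\zeta\le\delta(n+N)+\delta^2\le\varepsilon$. If $C=0$, the objective guarantee is trivial. Finally,
$$
\langle A_i,RX'\rangle-b_i=-\zeta\,(b_i-R\operatorname{tr}A_i).
$$
So $RX'$ is an $\varepsilon$-solution. The embedding changes $m$ and $n$ only by constant factors.

### 8.2 Proof of Theorem 1

It remains to bound (13). Let $\omega(a,b,c)$ be the exponent of $\mathcal M(n^a,n^b,n^c)$. This function is symmetric, homogeneous and convex [LR83]. We use the following bounds [Uzn26, Theorem 1.1 and Corollary 1.2]:
$$
\omega(a,b,c)=a+b\ \ \text{if } c\le\frac{ab}{a+b},\qquad\qquad\omega(1,k,1)\le1+k+\frac1{4k}\ \ \text{if }k\ge\frac12 . \tag{14}
$$
Cutting into square blocks also gives $\omega(x,z,x)\le z+5x/4$ for $z\ge x$.

Choose
$$
K=\big\lfloor\min\{n/\sqrt\ell,\ n^2/m,\ m/n^{1/4}\}\big\rfloor,
$$
and write $K=\Theta(n^\kappa)$. By (12), $\mathcal C(K)=O(mn^2)$. So the first term of (13) has exponent
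$$
e_0=\frac{1-\kappa}2+x+2 .
$$
The exponent of the second term is the maximum, over $\kappa\le y\le1$, of
$$
f_1(y)=\frac{1-y}2+\omega(1+x,1,y)\qquad\text{and}\qquad f_2(y)=\frac{1-y}2+\omega(x,1+y,x).
$$
Both functions are convex, so it suffices to check the endpoints. In each case below, $\kappa\le7/12\le(1+x)/(2+x)$. Hence $f_1(\kappa)=e_0$ by (14).

*Case $1\le x\le3/2$.* Here $\kappa=1/2$ and $e_0=x+9/4$. The other three values satisfy
$$
f_2(\kappa)\le\frac74+\frac{5x}4\le e_0,\qquad f_1(1)\le x+\frac94,\qquad f_2(1)=x\,\omega(1,2/x,1)\le2+x+\frac{x^2}8 .
$$

*Case $3/2\le x\le2$.* Here $\kappa=2-x$, and
$$
e_0=\frac{3x+3}2=2+x+\frac{x^2}8-\frac{(2-x)^2}8 .
$$
The convex function $x\mapsto\omega(x,3-x,x)$ is at most $27/8$ at $x=3/2$, and equals $4$ at $x=2$. It is therefore at most $x+2$ on this interval, which gives $f_2(\kappa)\le e_0$. The bounds on $f_1(1)$ and $f_2(1)$ are as in the first case.

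*Case $5/8\le x\le1$.* Here $\kappa=\min\{1-x/2,\ x-1/4\}$, and
$$
e_0=\max\Big\{2+\frac{5x}4,\ \frac{21}8+\frac x2\Big\}.
$$
For every $0\le y\le1$, we have $f_2(y)\le(3+y)/2+5x/4\le e_0$. Since $x(1+x)\ge1$, (14) gives
$$
f_1(1)\le2+x+\frac1{4(1+x)}\le2+\frac{5x}4\le e_0 .
$$

These are the exponents claimed in Theorem 1. ∎

### 8.3 Proof of Theorem 2

Run the same algorithm with $K=n$. The expected number of frames and of calls of Contract is $\widetilde O(\log(1/\varepsilon))$.

For each frame, write down $P$ as an $n^2\times n^2$ matrix. This costs $O^*(\mathcal M(n^2,m,n^2))$. The same bound covers building the frame, because congruence by $F$ is a linear map on $\mathbb R^{n^2}$. Then compute every $P\Phi$ in $\widetilde O(n^4)$ total time by Walsh–Hadamard transforms.

Each coefficient
$$
\langle\Phi,r(w)\rangle=\langle P\Phi,\psi(w)\rangle-\langle\Phi,W^{-1}+c\rangle
$$
now costs $O(n^2)$. Use only the output sampling of Lemma 6, with $v=r(w)$ and $s=n$. By (2) and (11), this satisfies (9) with $\nu=O(\log^2n)$. Each of the $\widetilde O(n)$ steps of a call takes $\widetilde O(n^3)$ time. This proves the first claim.

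A linear program is the case of diagonal data. Then $Z(t)$ is diagonal, we take the frames to be diagonal, and $P$ is an $n\times n$ matrix that can be formed in time $O^*(\mathcal M(n,m,n))$.

Draw one of the $n$ diagonal matrices $\Phi_{0,\alpha'}$ uniformly, and return $g=\langle\Phi,r\rangle\Phi$. Then $\mathbb Eg=r$ and $\mathbb E\|g\|^2=\|r\|_F^2$, so (9) holds with $\nu=1$. All iterates stay diagonal. After $\widetilde O(n^2)$ preprocessing, each of the $\widetilde O(n)$ steps of a call takes $\widetilde O(n)$ time. ∎
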